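\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{sch}[thm]{Scholium}
\theoremstyle{definition}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Cat}{\mathcal{C}\mathit{at}_\infty}
\newcommand{\ho}{\operatorname{\mathbf{Ho}}}
\newcommand{\lc}{\mathbf{LC}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\PSh}{\operatorname{PSh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sd}{\operatorname{Sd}}
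\newcommand{\Span}{\operatorname{Span}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cst}[1]{\underline{#1}}
\newcommand{\To}{\longrightarrow}

\title{Rigidity of unstable homotopy categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that many homotopy theories are determined by their homotopy category,
regarded as an ordinary category with no further structure. This holds for
spaces, for locally constant functors on a small category, for sheaves of spaces
on any site, for parametrized objects of any presentable stable
$\infty$-category, and for $\infty$-categories. In each case, every equivalence
with the homotopy category of a complete and cocomplete model category lifts to
an equivalence of homotopy theories, uniquely up to homotopy. We deduce a Galois
reconstruction theorem which uses no derivator. Finally, for every $n$, we
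construct two inequivalent presheaf $\infty$-topoi with the same homotopy
$n$-category.
\end{abstract}
\maketitle
\tableofcontents

\section{Models of a homotopy category}

\begin{paragr}
We use the language of $\infty$-categories \cite{HTT,Ci3}. We write $\ho(\C)$ for
the homotopy category of $\C$, $[A,Y]$ for its sets of maps, and $\Map_\C(A,Y)_f$
for the component of a map $f$ in a mapping space. The $\infty$-categories of
spaces, of small $\infty$-categories and of presheaves of spaces on $I$ are
denoted by $\Spc$, $\Cat$ and $\PSh(I)$. A \emph{subtopos} is an accessible left
exact localization. For a presentable $\infty$-category $\D$, we let $\Loc(\D)$
be the total $\infty$-category of the cartesian fibration over $\Spc$ with fibers
$\Fun(K,\D)$. Its objects are the spaces equipped with a locally constant system
of coefficients in $\D$.
\end{paragr}

\begin{paragr}
By a \emph{model} we mean a locally small $\infty$-category with small limits and
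colimits. Any complete and cocomplete Quillen model category defines a model with
the same homotopy category; see \cite[Chapter 7]{Ci3}. For two models $\X$ and
$\C$, let $\Eq(\X,\C)$ be the space of equivalences from $\X$ to $\C$. Its
fundamental groupoid maps to the groupoid of equivalences of ordinary categories:
\begin{equation}\label{comparison}
\Pi_1\Eq(\X,\C)\To\Eq(\ho(\X),\ho(\C))\,.
\end{equation}
We call $\X$ \emph{rigid} if \eqref{comparison} is an equivalence for
\emph{every} model $\C$. The category $\ho(\X)$ then has only one model, and has
the same self-equivalences as this model.
\end{paragr}

\begin{thm}\label{main}
The following $\infty$-categories are rigid.
\begin{itemize}
\item[(a)] Any subtopos of $\PSh(I)/B$, where $I$ is a small ordinary category
and $B$ is a presheaf of spaces on $I$.
\item[(b)] $\Loc(\D)$, for any presentable stable $\infty$-category $\D$.
\item[(c)] $\Cat$.
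\end{itemize}
\end{thm}

\begin{paragr}
Case (a) includes spaces, spaces over a fixed base, diagrams of spaces, the
equivariant homotopy theory of a discrete group, and sheaves or hypersheaves on
an ordinary Grothendieck site. For instance, a combinatorial model category whose
homotopy category is abstractly equivalent to that of CW-complexes is connected
to simplicial sets by Quillen equivalences (use \cite{Du} and
\cite[A.3.7]{HTT}). The theorem does not extend to all $\infty$-topoi, even if
one remembers the homotopy $n$-category $h_n$, obtained by truncating all mapping
spaces to $(n-1)$-types.
\end{paragr}

\begin{thm}\label{exotic}
For every $n\geq1$, there are $\infty$-categories $I_0$ and $I_1$, with finitely
many objects, such that $h_n\PSh(I_0)\simeq h_n\PSh(I_1)$ while $\PSh(I_0)$ and
$\PSh(I_1)$ are not equivalent.
\end{thm}

\begin{paragr}
Cisinski \cite[Section 4]{Ci1}, following To\"en \cite{To1}, recovers a homotopy
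type from its derivator of locally constant functors, and Renaudin \cite{Re}
recovers any combinatorial model category from its derivator. These results use
the homotopy categories of diagrams of all shapes. The idea that the single
category $\ho(\Spc)$ should know its own structure goes back to Grothendieck's
``inspiring assumption'' \cite{Gr}, which concerns the case $\X=\C=\Spc$ of
\eqref{comparison}; its analogue for derivators is in \cite{Ci2}.

The closest results on uniqueness of models are stable ones: Schwede's theorem
for spectra \cite{Schw}, and the uniqueness of enhancements of derived categories
\cite{LO,CNS}; see \cite{CNS2} for a recent account. There, the competing model
is assumed to be stable and the equivalence to be triangulated. In Theorem
\ref{main}, no exactness or presentability property of $\C$ is assumed, and the
equivalence need not respect any structure. To our knowledge, the uniqueness of
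the model in this sense is new already for $\Spc$.
\end{paragr}

\begin{paragr}\label{defs}
We will deduce Theorem \ref{main} from a criterion with two hypotheses.

Let $\X$ be presentable. For a space $K$, let $\cst K$ be the colimit in $\X$ of
the constant $K$-diagram with value the terminal object $1$. We say that $\X$ has
\emph{descent for spaces} if the colimit functor $\Fun(K,\X)\to\X/\cst K$ is an
equivalence for every $K$. Its inverse is then given by taking fibers, and the
colimit of the constant diagram with value $A$ is $A\times\cst K$. This property
holds in any $\infty$-topos \cite[6.1.3.9]{HTT}. It holds in $\Cat$ because any
functor to an $\infty$-groupoid is equivalent to a cocartesian fibration.

A map $A'\to A$ in an $\infty$-category is an \emph{epimorphism} if
$\Map(A,Y)\to\Map(A',Y)$ is an inclusion of components for every $Y$. Let $P$ be
a small poset with a greatest element $\omega$. A diagram $Z$ indexed by $P$ is
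\emph{taut} if, for all $p\leq q$, the map
$$\Map(Z_p,Z_q)\To\Map(Z_p,Z_\omega)$$
restricts to an equivalence between the components of the transition maps. A
\emph{taut resolution} of a diagram $X$ is a termwise epimorphism $Z\to X$ with
$Z$ taut. We say that $\X$ \emph{has taut resolutions} if every diagram indexed
by such a poset has one.
\end{paragr}

\begin{thm}\label{criterion}
A presentable $\infty$-category which has descent for spaces and has taut
resolutions is rigid.
\end{thm}

\begin{paragr}
Section \ref{sec2} shows that, under the first hypothesis, all models of
$\ho(\X)$ have the same epimorphisms and the same notion of tautness. Section
\ref{sec3} uses this to move coherent diagrams from one model to another, which
proves Theorem \ref{criterion}. Taut resolutions are constructed in Section
\ref{sec4}. The last two sections contain the applications and the proof of
Theorem \ref{exotic}.
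\end{paragr}

\section{Tensor products with bouquets of circles}\label{sec2}

\begin{paragr}\label{setup}
In this section, $\X$ is presentable and has descent for spaces, $\C$ is a model,
and an equivalence is given by which we identify $\ho(\X)$ and $\ho(\C)$ with a
single category $\HH$. Equalities between maps are equalities in $\HH$. Products
in $\X$ and in $\C$ agree, as both are products in $\HH$. We write $K\otimes A$
for the tensor product of a space and an object \emph{in $\C$}, whereas $\cst K$
is always formed \emph{in $\X$}.

A \emph{bouquet} is a space $K=B\Gamma$, with $\Gamma$ a nontrivial free group.
Fix one. Its base point and its projection to the point give maps
$$i:A\To K\otimes A\,,\qquad r:K\otimes A\To A\,,\qquad ri=1\,.$$
A map to $\cst K$ is \emph{trivial} if it factors through the base point. If
$\Gamma$ acts on an object $Y$ of $\X$, we denote by $j:Y\to Y_\Gamma$ the
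quotient in $\X$ and by $p:Y_\Gamma\to\cst K$ its structure map. We will use three
facts.
\begin{itemize}
\item[Qa] A map out of $Y$ which is $\Gamma$-invariant in $\HH$ factors through
$j$. The same holds for actions and quotients in $\C$.
\item[Qb] A map $u$ to $Y_\Gamma$ such that $pu$ is trivial factors through $j$.
\item[Qc] If $ju=jv$, and if $v$ factors through an equivariant map $Y_0\to Y$ of
$\X$, where $Y_0$ has the trivial action, then $u=v$.
\end{itemize}
Property Qa holds because $K$ is a graph, and Qb because $Y$ is the fiber of $p$.
For Qc, descent gives $Y\times_{Y_\Gamma}Y\simeq\cst\Gamma\times Y$. Hence $u$ is
the translate of $v$ by a map to $\cst\Gamma$, and this translate is $v$.
\end{paragr}

\begin{paragr}\label{admissible}
Let $N$ be a nontrivial acyclic group, let $G=N*\Gamma$, and let $N'$ be the
kernel of $G\to\Gamma$. As $N'$ is the free product of the groups
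$\gamma N\gamma^{-1}$, it is acyclic. Its centralizer in $G$ lies in each of these
groups, and so is trivial. The group $\Gamma$ acts in $\X$ on the pointed object
$W=\cst{BN'}$, with $W_\Gamma=\cst{BG}$. The base point gives a section
$\zeta:\cst K\to W_\Gamma$ of $p$.

Choose an action of $\Gamma$ on the pointed object $W$ \emph{in $\C$} which
induces the same action in $\HH$. This is possible as $\Gamma$ is free, and what
follows is valid for any choice. For an object $A$ with trivial action, let
$k:A\times W\to T_A$ be the quotient in $\C$. The equivariant maps
$A\to A\times W\to A$ induce
$$\sigma:K\otimes A\To T_A\,,\qquad\pi:T_A\To K\otimes A\,,\qquad\pi\sigma=1\,.$$
A map $q:K\otimes A\to\cst K$ is \emph{admissible} if $q=p\varphi\sigma$ for some
$\varphi:T_A\to W_\Gamma$ such that $\varphi k=j\,\pr_W$. Admissible maps exist by
Qa. If $q$ is admissible, so is its composite with the map
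$K\otimes A'\to K\otimes A$ induced by any $A'\to A$.
\end{paragr}

\begin{lemma}\label{lower}
There is a map $s:A\times\cst K\to K\otimes A$ which restricts to $i$ over the
base point, and such that $qs=\pr_{\cst K}$ for every admissible $q$.
\end{lemma}

\begin{proof}
By Qa in $\X$, there is a map $\psi:A\times W_\Gamma\to T_A$ with
$\psi(1\times j)=k$. We put $s=\pi\psi(1\times\zeta)$, which restricts to $i$. Let
$q=p\varphi\sigma$ be admissible. It suffices to prove that
$$p\varphi=q\pi\qquad\text{and}\qquad\varphi\psi=\pr_{W_\Gamma}\,.$$

For the first equality, consider the $\Gamma$-equivariant map
\begin{equation}\label{connfib}
\Map_\C(A,\cst K)_0\To\Map_\C(A\times W,\cst K)_0
\end{equation}
between the components of the trivial maps. If $L$ is the loop object of $\cst K$
in $\C$, its effect on fundamental groups is
$$[A,L]\To[A\times W,L]=[BN',\Map_\X(A,L)]\,.$$
Since $L$ is a group object of $\HH$, the components of $\Map_\X(A,L)$ have
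abelian fundamental groups. Every map to this space from the acyclic space $BN'$
is therefore homotopic to a constant. Thus \eqref{connfib} is surjective on
$\pi_1$, and has connected fibers. As $K$ is a graph, every homotopy fixed point
of its target lifts to its source. Now $p\varphi$ is such a fixed point, because
$p\varphi k$ is trivial. Hence $p\varphi=q'\pi$ for some $q'$, and composing with
$\sigma$ gives $q'=q$.

For the second equality, note that the component of the base point in
$\Map_\X(A,\cst{BG})$ is the classifying space of the discrete group
$[A,\cst G]$. By descent, the elements of this group are the decompositions of $A$
as a disjoint sum indexed by $G$. Let $\iota:G\to[A,\cst G]$ be the canonical map.
Since $N'$ has trivial centralizer in $G$, the group $\iota(N')$ has trivial
centralizer in $[A,\cst G]$. The map $\varphi\psi$ corresponds to a conjugacy class
of homomorphisms $\rho:G\to[A,\cst G]$. As $\varphi\psi(1\times j)=j\,\pr_W$, we may
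assume that $\rho=\iota$ on $N'$. This subgroup is normal, so
$\iota(g)^{-1}\rho(g)$ centralizes $\iota(N')$ for all $g\in G$. Thus $\rho=\iota$.
\end{proof}

\begin{lemma}\label{upper}
There is an admissible map $q:K\otimes A\to\cst K$ such that $c=irc$ for every map
$c$ to $K\otimes A$ for which $qc$ is trivial.
\end{lemma}

\begin{proof}
Put $Q=K\otimes A$. Let $Q^\Gamma$ be the product of copies of $Q$ indexed by
$\Gamma$. In $\X$ and in $\C$, the group $\Gamma$ acts on it by permuting the
factors, and the diagonal $\delta:Q\to Q^\Gamma$ is equivariant for the trivial
action on $Q$. Let $E=(Q^\Gamma)_\Gamma$ be the quotient in $\X$. The diagonal
induces a map $d:Q\times\cst K\to E$ over $\cst K$, which restricts to $j\delta$
over the base point.

We first define $q$. Let $T'$ be the quotient of $Q^\Gamma\times W$ in $\C$. By Qa,
there is a map $T'\to(Q^\Gamma\times W)_\Gamma$ under $Q^\Gamma\times W$. Its
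projections $\chi_1:T'\to E$ and $\chi_2:T'\to W_\Gamma$ satisfy
$p\chi_1=p\chi_2$. Let $\lambda:T_A\to T'$ be induced by $\delta i\times1_W$, and
set
$$u_0=\chi_1\lambda\sigma:Q\To E\,,\qquad q=pu_0=p\chi_2\lambda\sigma\,.$$
Then $q$ is admissible, and $u_0i=j\delta i$. We claim that
\begin{equation}\label{unique}
\text{$u_0$ is the only map $u:Q\to E$ with $pu=q$ and $ui=j\delta i$.}
\end{equation}

Write $M=\Map_\C(A,-)$. For any bouquet $B\Gamma'$, the maps
$u:B\Gamma'\otimes A\to Y$ with $ui=f$ correspond to the conjugacy classes of
homomorphisms $\Gamma'\to\pi_1(M(Y),f)$. Put $\Pi=\pi_1(M(Q),i)$ and
$\Pi_E=\pi_1(M(E),j\delta i)$. The $\Gamma$-space $M(Q^\Gamma)=M(Q)^\Gamma$ has the
fixed point $\delta i$. Using the base point of $W$, its space of homotopy orbits
maps to $M(T')$, and then to $M(E)$ by $\chi_1$. We get a homomorphism
$$\kappa:\Pi^\Gamma\rtimes\Gamma\To\Pi_E\,.$$
Its restriction to $\Pi^\Gamma$ is induced by $j$, and its restriction to $\Gamma$
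corresponds to $u_0$.

The homomorphism $p_*:\Pi_E\to\pi_1M(\cst K)$ is onto, because $pd$ is a
projection. Its kernel is contained in $\kappa(\Pi^\Gamma)$. Indeed, a surjection
from a free group $\Gamma'$ onto this kernel gives a map
$u:B\Gamma'\otimes A\to E$ with $pu$ trivial. We have $u=jv$ by Qb, and
$vi=\delta i$ by Qc. The kernel is thus conjugate to a subgroup of
$\kappa(\Pi^\Gamma)$, and it is normal.

Now let $u$ be as in \eqref{unique}, represented by $\rho:\Gamma\to\Pi_E$. As $p_*$
is onto, we may assume that $p_*\rho=p_*\kappa|_\Gamma$. Lifting on a basis of
$\Gamma$, we can write $\rho=\kappa\rho'$, where $\rho'(\gamma)=x_\gamma\gamma$ is a
splitting of $\Pi^\Gamma\rtimes\Gamma\to\Gamma$. Every such splitting is conjugate
to the standard one: with the convention $(\gamma x)(t)=x(\gamma^{-1}t)$, the
function $y(t)=x_t(t)$ satisfies $x_\gamma=y\cdot(\gamma y)^{-1}$. This proves
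\eqref{unique}.

It follows that $d\circ(1,q)=d\circ(ir,q)$. If $qc$ is trivial, composing with $c$
gives $j\delta c=j\delta irc$. By Qc we have $\delta c=\delta irc$, whence $c=irc$.
\end{proof}

\begin{prop}\label{tensor}
For every admissible $q$, the map $(r,q):K\otimes A\to A\times\cst K$ is an
isomorphism. In particular, there is an isomorphism
$K\otimes A\simeq A\times\cst K$ which is natural in $A\in\HH$ and compatible with
the maps from and to $A$.
\end{prop}

\begin{proof}
Take $s$ as in Lemma \ref{lower} and $q_0$ as in Lemma \ref{upper}. By means of
$q_0$, regard $s$ as a map of $\X/\cst K$. By descent, $K\otimes A$ is the quotient
in $\X$ of the fiber $c:F\to K\otimes A$ of $q_0$, and $s$ is the quotient of an
equivariant map $\tilde s:A\to F$ with $c\tilde s=i$. We have $rc\tilde s=1$. We
also have $c=irc=c\tilde src$, so that $1=\tilde src$ by Qc. Hence $\tilde s$ and
$s$ are invertible.

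For any admissible $q$, the map $(r,q)s$ is an endomorphism of $A\times\cst K$ over
$\cst K$ which induces $ri=1$ on the fiber. It is invertible by descent, and so is
$(r,q)$. For the last assertion, choose an admissible map for $A=1$ and pull it
back to every $A$.
\end{proof}

\begin{paragr}
Free homotopy classes of maps from spheres do not detect equivalences; see
\cite{AC} and the references therein. A familiar remedy is to use large bouquets.
For a pointed space $V$, let $V_n$ be the component of the constant map in the
space of free maps $(S^1)^n\to V$.
\end{paragr}

\begin{lemma}\label{test}
Let $V\to V'$ be a pointed map, and let $K$ be a bouquet with at least as many
circles as any of the groups $\pi_1(V'_n)$ has elements. If $[K,V_n]\to[K,V'_n]$ is
bijective for all $n\geq0$, then $V_0\to V'_0$ is an equivalence.
\end{lemma}

\begin{proof}
These are sets of conjugacy classes of homomorphisms from $\pi_1(K)$. Injectivity
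at the trivial class shows that $\pi_1(V_n)\to\pi_1(V'_n)$ is injective. Lifting a
surjection onto $\pi_1(V'_n)$ up to conjugacy shows that it is onto. For $k\geq1$,
the group $\pi_{k+1}(V_n)$ is the kernel of $\pi_k(V_{n+1})\to\pi_k(V_n)$, and we
conclude by induction on $k$.
\end{proof}

\begin{cor}\label{transfer}
Let $a:A'\to A$, $f:A\to Y$ and $b:Y\to Y'$ be maps of $\HH$. The map
$$\Map(A,Y)_f\To\Map(A',Y')_{bfa}$$
is an equivalence for $\X$ if and only if it is one for $\C$. In particular, $\X$
and $\C$ have the same epimorphisms.
\end{cor}

\begin{proof}
For $V=\Map_\C(A,Y)$, pointed by $f$, the set $[K,V_n]$ consists of the maps
$K\otimes S^1\otimes\dots\otimes S^1\otimes A\to Y$ whose composite with $i$ is
$fr^n$. Proposition \ref{tensor} identifies it with the corresponding set for
$\Map_\X(A,Y)$, compatibly with $a$ and $b$. The first assertion thus follows from
Lemma \ref{test}. The map $a$ is an epimorphism if and only if it is an
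epimorphism of $\HH$ and the displayed map is an equivalence for $b=1$ and all $f$.
\end{proof}

\begin{paragr}
A \emph{lifting} on a full subcategory $\U\subset\X$ is a functor $\Psi:\U\to\C$
together with an isomorphism between $\ho(\Psi)$ and the inclusion
$\ho(\U)\subset\HH$. An isomorphism of liftings is an isomorphism of functors which
is compatible with these data. All subcategories of $\X$ below are full.
\end{paragr}

\begin{cor}\label{ff}
For every small $\U\subset\X$, there is a small $\U'\supset\U$ such that any
lifting on $\U'$ is fully faithful on $\U$.
\end{cor}

\begin{proof}
Choose a bouquet $K_1$ which is large enough, in the sense of Lemma \ref{test},
for all the spaces $\Map_\C(A,Y)$ with $A,Y\in\U$ and all base points. Let $\U'$ be
small, closed under finite products, and contain $\U$ as well as the objects
$\cst K$, $W$ and $W_\Gamma$ attached to $K=K_1$ and to $K=S^1$.

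Let $\Psi$ be a lifting on $\U'$. For these two bouquets and for $A\in\U'$, consider
the comparison map $K\otimes\Psi(A)\to\Psi(A\times\cst K)$. By naturality, it has
the form $(r,q)$, where $q$ is pulled back from the comparison map $q_1$ for $A=1$.
In \ref{admissible}, take the action on $W$ induced by $\Psi$, and let
$\varphi:T_1\to\Psi(W_\Gamma)$ be the comparison map for the quotient. Then
$q_1=p\varphi\sigma$, so that $q$ is admissible. By Proposition \ref{tensor}, $\Psi$
preserves tensor products with $K_1$ and with $S^1$. As $\ho(\Psi)$ is fully
faithful, the map $\Map_\X(A,Y)\to\Map_\C(\Psi A,\Psi Y)$, for $A,Y\in\U$, is
bijective on $\pi_0$ and satisfies the hypothesis of Lemma \ref{test} at every base
point.
\end{proof}

\section{Lifting of equivalences}\label{sec3}

\begin{paragr}
We keep the setting of \ref{setup}, and assume moreover that $\X$ has taut
resolutions. We will use that every small $\infty$-category is a localization of a
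small poset; see \cite{BK} or \cite[Section 6.3.7]{Ker}.
\end{paragr}

\begin{lemma}\label{contractible}
Let $P$ be a poset, and $(d_p)_{p\in P}$ a family of objects of an
$\infty$-category $\D$. Suppose given contractible components
$M_{pq}\subset\Map(d_p,d_q)$, for $p\leq q$, which contain the identities and are
stable under composition. Consider the functors $\Phi:P\to\D$ equipped with
isomorphisms $\Phi(p)\simeq d_p$ which carry the transition maps into the $M_{pq}$.
They form a contractible space.
\end{lemma}

\begin{proof}
The objects $(p,d_p)$ and the maps in the $M_{pq}$ define a subcategory of the
quasi-category $P\times\D$. Its projection to $P$ is a trivial fibration, and the
space in question is equivalent to the space of sections of this projection.
\end{proof}

\begin{prop}\label{local}
For every small $\U\subset\X$, there is a small $\U'\supset\U$ such that the
following hold.
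\begin{itemize}
\item[(a)] There exists a lifting on $\U$.
\item[(b)] Any two liftings on $\U'$ have isomorphic restrictions to $\U$.
\item[(c)] An automorphism of the inclusion $\U'\to\X$ whose components are
identities in $\HH$ is homotopic to the identity on $\U$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a localization $P_0\to\U$, with $P_0$ a poset. Let $P$ be obtained by adding
a greatest element $\omega$, and extend the given functor to $X:P\to\X$ by
$X_\omega=1$. Choose a taut resolution $Z\to X$, and let $\U'$ contain $\U$, $1$ and
the $Z_p$.

Let $\Span(\C)$ be the $\infty$-category of diagrams $Y\leftarrow Z'\to Z_\omega$
in $\C$, with $Z_\omega$ fixed. By choosing representatives in $\C$ of maps of
$\HH$, we get objects
$$d_p=(X_p\longleftarrow Z_p\To Z_\omega)$$
of $\Span(\C)$. For $p\leq q$, let $M_{pq}$ be the space of maps $d_p\to d_q$ whose
middle component is, in $\HH$, the transition map of $Z$. This space is
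contractible. Indeed, by Corollary \ref{transfer}, $Z_p\to X_p$ is an epimorphism
of $\C$. Hence $\Map(d_p,d_q)$ is the union of those components of
$\Map_{\C/Z_\omega}(Z_p,Z_q)$ on which the composite $Z_p\to X_q$ factors through
$X_p$ in $\HH$. The transition map has this property, so $M_{pq}$ is a fiber of the
map between the components of the transition maps in $\Map_\C(Z_p,Z_q)$ and
$\Map_\C(Z_p,Z_\omega)$. The latter map is an equivalence, by tautness and Corollary
\ref{transfer}. Note that the points of $M_{pq}$ induce the transition map
$X_p\to X_q$ in $\HH$.

Lemma \ref{contractible} now gives a functor $P\to\Span(\C)$, hence a functor
$P_0\to\C$ which induces the diagram $X$ in $\HH$. It inverts the maps which become
invertible in $\U$, and so factors through $\U$. As $\ho(\U)$ is the ordinary
localization of $P_0$, the result is a lifting. This proves (a).

A lifting $\Psi$ on $\U'$ can be applied to the resolution. After choosing a
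representative of the isomorphism $\Psi(Z_\omega)\simeq Z_\omega$, we get a functor
$P\to\Span(\C)$. Since the shape of a span is a free category, its value at $p$ is
isomorphic to $d_p$, by a map which induces the given isomorphisms
$\Psi(Z_p)\simeq Z_p$ and $\Psi(X_p)\simeq X_p$ of $\HH$. Its transition maps then
lie in the $M_{pq}$. By Lemma \ref{contractible}, two liftings become isomorphic on
$P_0$, compatibly with their structures. Assertion (b) follows, as
$\Fun(\U,\C)\to\Fun(P_0,\C)$ is fully faithful.

Let $\alpha$ be an automorphism as in (c). A homotopy from $\alpha_{Z_\omega}$ to
the identity makes $\alpha$ an automorphism of the functor $P\to\Span(\X)$ defined
by the resolution. Its components lie in the spaces $M_{pp}$, now formed for
$\C=\X$. By Lemma \ref{contractible}, it is homotopic to the identity. The same is
then true of the restriction of $\alpha$ to $P_0$, and hence to $\U$.
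\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Fix a small dense subcategory $\U_0\subset\X$, and let $\U_0'$ be attached to it by
Proposition \ref{local}. In this proof, $\U$ ranges over the small subcategories
containing $\U'_0$. Any equivalence defined on $\X$ is the left Kan extension of
its restriction to $\U_0$. The spaces of isomorphisms between two such equivalences
are therefore the same over $\X$, over $\U$ and over $\U_0$.

To see that \eqref{comparison} is fully faithful, it suffices to consider a
self-equivalence $\Phi$ of $\X$ and an isomorphism $\beta:\ho(\Phi)\simeq1$. By
Proposition \ref{local} (b) for $\C=\X$, there is for each $\U$ an isomorphism
$\Phi\simeq1$ which induces $\beta$ on $\ho(\U)$. By (c), it is unique up to
homotopy. Its class is thus independent of $\U$, and is the unique class which
induces $\beta$.

For essential surjectivity, identify $\ho(\X)$ and $\ho(\C)$ by a given
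equivalence. Call a lifting on a small subcategory \emph{extendable} if it extends,
up to isomorphism, to every larger small subcategory. By Proposition \ref{local} (a)
and (b), each small subcategory carries an extendable lifting, unique up to
isomorphism. These liftings are stable under restriction, and they are fully
faithful by Corollary \ref{ff}. Denote them by $\Psi_\U$ and $\Psi_{\U_0}$. Let
$y:\X\to\PSh(\U_0)$ be the restricted Yoneda embedding, and put
$$R:\C\To\PSh(\U_0)\,,\qquad R(Y)=\Map_\C(\Psi_{\U_0}(-),Y)\,.$$
We have $R\Psi_\U\simeq y|_\U$, and any two objects of $\C$ lie in the essential
image of some $\Psi_\U$. Hence $R$ is fully faithful, with the same essential image
as $y$. We get an equivalence $\Psi:\X\to\C$ with $R\Psi\simeq y$, and therefore
with $\Psi|_\U\simeq\Psi_\U$ for all $\U$.

It remains to identify $\ho(\Psi)$. Let $\Lambda(\U)$ be the set of structures of
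extendable lifting on the functor $\Psi|_\U$. It is not empty. The group
$\pi_0\operatorname{Aut}(1_\X)$ acts on it, transitively by the uniqueness of
extendable liftings, and freely by Proposition \ref{local} (c). The restriction
maps between these sets are equivariant, hence bijective. An element of
$\Lambda(\U'_0)$ thus extends compatibly to every $\U$, and gives an isomorphism
between $\ho(\Psi)$ and the given equivalence.
\end{proof}

\section{Taut resolutions}\label{sec4}

\begin{prop}\label{rescat}
The $\infty$-category $\Cat$ has taut resolutions.
\end{prop}

\begin{proof}
Represent a diagram by a strict diagram of quasi-categories $Y_p$, and let $Z_p$ be
the category of simplices of $Y_p$. The last vertex map $Z_p\to Y_p$ is natural. It
is a localization \cite[Tag 04JV]{Ker}, hence an epimorphism. The only isomorphisms
of $Z_p$ are the identities, so all mapping spaces with target $Z_p$ are discrete,
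and $Z$ is taut.
\end{proof}

\begin{paragr}\label{epis}
In the presence of pushouts, a map is an epimorphism if and only if its codiagonal
is invertible. Thus epimorphisms are stable under colimits, are preserved by
colimit preserving functors, are detected termwise in presheaves, and are stable
under base change in an $\infty$-topos. In $\Spc$, they are the maps with acyclic
fibers, and a map factors through an epimorphism $e$ if and only if it kills the
kernels of $\pi_1(e)$; see \cite{HH,Ra}.

In an $\infty$-topos, we call a map \emph{\'etale} if it is $0$-truncated, and a
\emph{cover} if it is an effective epimorphism. A map is \emph{connected} if it and
its diagonal are covers. Connected maps and \'etale maps form a factorization
system, which is preserved by inverse image functors. The \'etale maps of $\Spc$
are those with discrete fibers.
\end{paragr}

\begin{lemma}\label{tautcrit}
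Let $Z$ be a diagram in an $\infty$-topos, such that all the maps $Z_q\to Z_\omega$
are \'etale. Assume that each $Z_p$ has a cover $L_p\to Z_p$ such that, for
$q\geq p$, there is only one map $L_p\to Z_q$ over $Z_\omega$. Then $Z$ is taut.
\end{lemma}

\begin{proof}
The space of maps $Z_p\to Z_q$ over $Z_\omega$ is a nonempty set. It injects into
the set of maps $L_p\to Z_q$ over $Z_\omega$, and so is a point. This space is the
fiber of $\Map(Z_p,Z_q)\to\Map(Z_p,Z_\omega)$ at the transition map.
\end{proof}

\begin{paragr}
For sheaves on ordinary sites, we use the following form of the theorem of Kan and
Thurston \cite{KT}. The construction is that of \cite{BDH,Mau}, with one more group
attached at each vertex.
\end{paragr}

\begin{lemma}\label{KT}
One can associate functorially with a simplicial set $Y$ an epimorphism of spaces
$Z(Y)\to Y$, a set $V(Y)$, and a cover $V(Y)\times S^1\to Z(Y)$ whose composite to
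$Y$ factors naturally through $V(Y)$, with the following property. For
$Y'\subset Y$, the map $Z(Y')\to Z(Y)$ is \'etale, and the loop attached to any
$v\in V(Y')$ has exactly one fixed point in the fiber of this map at $v$.
\end{lemma}

\begin{proof}
Call a semi-simplicial set \emph{regular} if each simplex has distinct vertices. We
define by induction acyclic aspherical CW-complexes $D^n$, functorial in the face
maps, and write $D(S)$ for the realization of a semi-simplicial set $S$ in which
$\Delta^n$ is replaced by $D^n$. We prove at the same time that, for $S$ regular of
dimension $\leq n$, the components of $D(S)$ are aspherical and $D(S')\to D(S)$ is
$\pi_1$-injective for all $S'\subset S$.

We take a point for $D^0$ and an interval for $D^1$. For $n\geq2$, the space
$D(\partial\Delta^n)$ is connected and aspherical. Embed its fundamental group in an
acyclic group $G_n$, as one can do with any group \cite{BDH}, and let $D^n$ be the
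mapping cylinder of $D(\partial\Delta^n)\to BG_n$. If $S$ is regular of dimension
$\leq n$, then $D(S)$ is obtained from $D(\mathrm{sk}_{n-1}S)$ by gluing aspherical
spaces along $\pi_1$-injective aspherical subspaces. By Whitehead's theorem on such
amalgams, $D(S)$ has aspherical components and $D(\mathrm{sk}_{n-1}S)\to D(S)$ is
$\pi_1$-injective. This applies to every subcomplex $S''$ of $S$. Hence, when a
simplex of $S$ is attached to $S''$, the attaching map
$D(\partial\Delta^k)\to D(S'')$ is $\pi_1$-injective, and so is the inclusion of
$D(S'')$ in the resulting amalgam. Attaching simplices one at a time proves the
assertion for $S'\subset S$.

Let $\Sd Y$ be the barycentric subdivision of the semi-simplicial set underlying
$Y$. It is regular and naturally weakly equivalent to $Y$, and $\Sd$ preserves
inclusions. Let $V(Y)$ be its set of vertices. Fix an acyclic group $N$ and an
element $g\neq1$ of $N$. We obtain $Z(Y)$ from $D(\Sd Y)$ by wedging on a copy
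$BN_v$ of $BN$ at each vertex $v$, and the loop at $v$ is $g\in N_v$. The map
$Z(Y)\to Y$ is a colimit of maps from acyclic spaces to the point, hence an
epimorphism. The map $Z(Y')\to Z(Y)$ is a $\pi_1$-injective map of $1$-types, hence
\'etale.

Write $G=\pi_1(Z(Y),v)=N_v*G_1$. The fiber at $v$ is a union of coset spaces $G/G'$,
one for each component of $Z(Y')$ over the component of $v$. If this component of
$Z(Y')$ does not contain $v$, then the retraction $G\to N_v$ kills $G'$, and $g$ has
no fixed point in $G/G'$. Otherwise $G'=N_v*G'_1$ with $G'_1\subset G_1$. By the
normal form in free products, $x^{-1}gx\in G'$ then implies $x\in G'$.
\end{proof}

\begin{prop}\label{ressheaves}
Any subtopos $\X$ of $\PSh(I)/B$, with $I$ a small ordinary category, has taut
resolutions.
\end{prop}

\begin{proof}
Let $X:P\to\X$ be a diagram. Its underlying functor $P\times I^{\mathrm{op}}\to\Spc$
is represented by a projectively cofibrant diagram $Y$ of simplicial sets. In each
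degree, $Y$ is a retract of a sum of representable functors. As $P$ is a poset, the
maps $Y_p\to Y_q$ are therefore injective. Applying Lemma \ref{KT} termwise, we get
in $\PSh(I)/B$ a termwise epimorphism $Z\to X$, with $Z_q\to Z_\omega$ \'etale, and
covers $L_p=V_p\times\cst{S^1}\to Z_p$.

By descent, the maps $L_p\to Z_q$ over $Z_\omega$ are the sections of
$F_{pq}\to V_p$, where $F_{pq}$ is the equalizer of the identity and of the
monodromy on $V_p\times_{Z_\omega}Z_q$. Lemma \ref{KT} says that $F_{pq}\to V_p$ is
invertible for $p\leq q$. The reflection $a$ onto $\X$ preserves colimits and finite
limits, and so preserves all these constructions and properties. By Lemma
\ref{tautcrit}, $aZ\to X$ is a taut resolution.
\end{proof}

\begin{paragr}\label{trees}
The $\infty$-topoi $\Loc(\D)$ need another construction. Fix a poset $P$ with a
greatest element $\omega$, and an infinite cardinal $\lambda\geq|P|$. Let
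$\mathcal G$ be the groupoid of functors $S$ from $P$ to sets of cardinality
$\leq\lambda$, such that $S_\omega$ is a point. An element $s\in S_p$ is the same as
a map $h_p\to S$ from the functor corepresented by $p$, and such a map is injective.
Given $s\in S_p$ and $s'\in S'_p$, we write $S\vee S'$ for the pushout under $h_p$.
It is also a pushout of diagrams of spaces.

We define a functor $T:\mathcal G\to\mathcal G$. A \emph{letter} of $S$ is a triple
$(p,s,n)$ with $s\in S_p$ and $n\in\mathbf N$. Let $(TS)_q$ be the set of pairs
$(w,t)$, where $w$ is a finite word in the letters and $t\in S_q$, modulo the
relations
$$\bigl(w\cdot(p,s,n),t\bigr)=(w,t)\qquad
\text{if $p\leq q$ and $t$ is the image of $s$.}$$
There are natural maps $\eta:S\to TS$ and $\rho:TS\to S$, given by
$\eta(t)=(\varnothing,t)$ and $\rho(w,t)=t$, with $\rho\eta=1$. Sorting words by
their first letter, we see that $TS$ is obtained from $S$ by attaching one copy of
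$TS$ along $h_p$ for each letter $(p,s,n)$. For a given $s\in S_p$, shifting the
index $n$ of the copies attached at $s$ gives an isomorphism
\begin{equation}\label{double}
TS\vee TS\simeq TS
\end{equation}
under $h_p$ and over $S$. It is natural with respect to isomorphisms of $(S,s)$.

For a diagram of spaces $X:P\to\Spc$, consider the space
$$M_p(X)=\colim_{S\in\mathcal G}\ \Map(S,X)\times S_p$$
of triples $(S,f,s)$ with $f:S\to X$ and $s\in S_p$. Evaluation is a map of diagrams
$M(X)\to X$, and $(S,f,s)\mapsto(TS,f\rho,\eta s)$ is an endomorphism of $M(X)$ over
$X$, which we still call $T$. Let $M^\infty(X)$ be the sequential colimit along $T$.
The map $M^\infty_p(X)\to M^\infty_\omega(X)$ is \'etale, and its fiber at $(S,f)$ is
the set $\colim_n(T^nS)_p$. All this is functorial in $X$. The next proof is a
variant of the infinite repetition arguments of \cite{Mat,BDH,HM}.
\end{paragr}

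\begin{lemma}\label{swindle}
The components of the fibers of $M^\infty_p(X)\to X_p$ are acyclic.
\end{lemma}

\begin{proof}
The fiber $F$ of $M_p(X)\to X_p$ at $x$ is the space of factorizations
$h_p\to S\to X$ of $x$, with $S\in\mathcal G$. The operation $\vee$ on $F$ is
associative and commutative up to homotopy, and \eqref{double} gives a homotopy
$T\vee T\simeq T$ between self-maps of $F$.

Let $F_0$ be a component of $F$, let $z_0\in F_0$, and put $y=Tz_0$, so that
$y\vee y\simeq y$. Define maps on $F_0$ and on $F_0\times F_0$ by
$$\alpha(z)=Tz\vee y\,,\qquad\mu(z,z')=Tz\vee Tz'\,,\qquad
\nu(z,z')=Tz\vee Tz'\vee y\,.$$
Both $\mu$ and $\nu$ restrict to $\alpha$ on each axis. On the diagonal, $\mu$
restricts to $T$ and $\nu$ to $\alpha$. Take homology with coefficients in a field.
For a primitive class $c$ of $F_0$ of positive degree, we get $T_*c=2\alpha_*c$ and
$\alpha_*c=2\alpha_*c$. Hence $T_*c=0$.

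By the K\"unneth formula, a map of connected spaces which vanishes on $H_j$ for
$0<j<k$ sends $H_k$ to primitive classes. By induction, $T^k$ vanishes on $H_j(F)$
for $0<j\leq k$. The colimit of $F$ along $T$ has therefore no homology in positive
degrees over any field, and its components are acyclic.
\end{proof}

\begin{prop}\label{respoints}
Let $\X$ be an $\infty$-topos in which every object is covered by a sum of copies of
$1$. Then $\X$ has taut resolutions.
\end{prop}

\begin{proof}
Let $X:P\to\X$ be a diagram. For each $p$, choose a set $V_p$ and a cover
$\cst{V_p}\to X_p$. For each pair $v,v'$ in $\coprod_{q\leq p}V_q$, choose a set
$R_p(v,v')$ which covers the fiber product of $v$ and $v'$ over $X_p$. Let $G_p$ be
the graph whose vertices and edges are the elements of the sets $V_q$ and
$R_q(v,v')$, for $q\leq p$. The diagram $G$ is built from cells $h_q\times\Delta^0$
and $h_q\times\Delta^1$, so these choices define a map $\cst G\to X$. Each
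$\cst{G_p}\to X_p$ is a cover by the choice of the vertices, and its diagonal is a
cover by the choice of the edges. It is thus connected.

The inclusions of graphs $G_p\subset G_\omega$ are \'etale. For $\lambda$ large
enough, their fibers at a point $z$ of $G_\omega$ form an object $S^z$ of
$\mathcal G$, equipped with a map to $G$. This defines a section of $M(G)\to G$.

Write $\X$ as a subtopos of the presheaves on a small $\infty$-category. Apply
$M^\infty$ objectwise to the diagram of presheaves $X$, and let $M:P\to\X$ be the
reflection of the result. The maps $M_q\to M_\omega$ are \'etale, and we have maps
$$\cst G\To\cst{M^\infty(G)}\To M$$
over $X$. Factor $M\to X$ as $M\to X'\to X$, a termwise connected map followed by a
termwise \'etale one. This factorization can be computed in presheaves, so
$M_p\to X'_p$ is an epimorphism by Lemma \ref{swindle}. By orthogonality,
$\cst G\to X'$ factors through a section $X\to X'$. Being a section of an \'etale
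map, it is a monomorphism. Put
$$Z=X\times_{X'}M\subset M\,.$$
The maps $Z_p\to X_p$ are connected epimorphisms, and the maps $Z_q\to Z_\omega$ are
\'etale. The map $\cst G\to M$ factors through $Z$. The vertices of $G_p$ cover
$X_p$, hence also $Z_p$.

Let $v$ be a vertex of $G_p$, and let $S=S^v$, with its element $s\in S_p$ given by
$v$. Exchanging the two summands in \eqref{double} gives, for each $n\geq0$, an
automorphism $g_n$ of $T^{n+1}S$ over $T^nS$ whose only fixed elements are the images
of $s$. The $g_n$ are loops at $v$ in $M^\infty_p(G)$. They define a map
$\cst{K_v}\to M_p$, with $K_v$ a countable bouquet. This map factors through the
subobject $Z_p$, since the base point does. For $q\geq p$, the pullback of
$M_q\to M_\omega$ to $\cst{K_v}$ comes from the covering space of $K_v$ with fiber
$\colim_n(T^nS)_q$. The image of $s$ is the only element of this set which is fixed
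by all the $g_n$, so the pullback has only one section. Lemma \ref{tautcrit} applies
with $L_p=\coprod_v\cst{K_v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cases (a) and (c) follow from Theorem \ref{criterion} and Propositions
\ref{ressheaves} and \ref{rescat}. If $\D$ is presentable and stable, Hoyois
\cite{Hoy} proves that $\Loc(\D)$ is an $\infty$-topos, whose hypercompletion is the
projection to $\Spc$, and whose $\infty$-connective objects form $\D$. Every object
$(K,E)$ receives the zero section from $\cst K=(K,0)$. This map becomes invertible in
the hypercompletion, and so is a cover. As $K$ is covered by a set, Proposition
\ref{respoints} applies, and we get case (b).
\end{proof}

\section{Galois correspondence without derivators}

\begin{paragr}
Let $A$ be a small category, with classifying space $|A|$. We write $\lc(A)$ for the
category $\lc(A,\mathit{sSet})$ of \cite{Ci1}, that is, the homotopy category of
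those diagrams of simplicial sets on $A$ whose transition maps are weak
equivalences. It is the homotopy category of $\Fun(|A|,\Spc)\simeq\Spc/|A|$.
\end{paragr}

\begin{cor}[Galois reconstruction]
For small categories $A$ and $B$, inverse image defines an equivalence of groupoids
$$\Pi_1\Eq(|A|,|B|)\To\Eq(\lc(B),\lc(A))\,.$$
In particular, $A$ and $B$ have the same homotopy type if and only if the ordinary
categories $\lc(A)$ and $\lc(B)$ are equivalent.
\end{cor}

\begin{proof}
The space of equivalences between two presheaf $\infty$-categories is the space of
equivalences between the idempotent completions of their index $\infty$-categories
\cite[5.1.4 and 5.1.6]{HTT}, and an $\infty$-groupoid is idempotent complete. Now
apply Theorem \ref{main} (a), with $I$ a point.
\end{proof}

\begin{paragr}
A stable homotopy theory is not determined by its triangulated homotopy category
\cite{Schl,DS}. It is determined by the ordinary category of all its locally
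constant systems of coefficients.
\end{paragr}

\begin{cor}
Two presentable stable $\infty$-categories $\D$ and $\D'$ are equivalent if and only
if the categories $\ho(\Loc(\D))$ and $\ho(\Loc(\D'))$ are equivalent.
\end{cor}

\begin{proof}
By Theorem \ref{main} (b), an equivalence of these categories lifts to an equivalence
of $\infty$-topoi. The latter preserves $\infty$-connective objects. The converse is
clear.
\end{proof}

\begin{cor}
Every self-equivalence of the ordinary category $\ho(\Cat)$ is uniquely isomorphic
to exactly one of the identity and the functor $Y\mapsto Y^{\mathrm{op}}$.
\end{cor}

\begin{proof}
To\"en \cite{To2} shows that the space $\Eq(\Cat,\Cat)$ is discrete and consists of
these two points. Apply Theorem \ref{main} (c).
\end{proof}

\section{Exotic models for categories of presheaves}

\begin{paragr}
We turn to Theorem \ref{exotic}. The idea is to twist a diagram of acyclic spaces
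around a sphere, in such a way that any colimit large enough to see the sphere
collapses these spaces.

Put $m=n+1$, and let $J$ be a set with $m+3$ elements. Let $P$ be the poset of
nonempty proper subsets of $J$, ordered by reverse inclusion. Its classifying space
is $S^{m+1}$. Adding the empty set gives a poset $P^+$ with a greatest element. Let
$\mathrm{Hig}$ be Higman's group on four generators. It is infinite and acyclic, and
has a finite classifying space \cite{DV}. We put $N=\mathrm{Hig}^{m+2}$. With the
projections as transition maps, $\sigma\mapsto N^\sigma$ is a diagram of acyclic
groups on $P^+$.

A class $e\in H^{m+1}(P;\ZZ)=\ZZ$ classifies a principal fibration with fiber
$K(\ZZ,m)$, which we view as a locally constant functor $E_e:P\to\Spc$. Define
$Y_e:P^+\to\Spc$ by
$$Y_e(\sigma)=E_e(\sigma)_+\wedge BN^\sigma\,,\qquad Y_e(\varnothing)=*\,.$$
The space $Y_e(\sigma)$ is connected, with fundamental group $N^\sigma$. The
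transition maps of $Y_e$ are epimorphisms, as are those of $BN^\bullet$.

Let $I_e$ be the $\infty$-category obtained from $P$ by adding an object $o$, with
$\Map(o,o)=*$, $\Map(o,\sigma)=Y_e(\sigma)$ and $\Map(\sigma,o)=\varnothing$. Let
$\Phi_e:\PSh(P)\to\Spc$ be the colimit preserving extension of $Y_e|_P$. Then
$\PSh(I_e)$ is the $\infty$-category of triples
\begin{equation}\label{triples}
\bigl(Z\in\PSh(P)\,,\ U\in\Spc\,,\ \Phi_e(Z)\to U\bigr)\,.
\end{equation}
Call a presheaf $Z$ on $P$ \emph{connected} if its colimit $|Z|$ is connected. In
this case, let $\tau(Z)\in P^+$ be the intersection of the subsets $\sigma$ such that
$Z(\sigma)$ is not empty. This is a functor on connected presheaves, which sends the
presheaf represented by $\sigma$ to $\sigma$.
\end{paragr}

\begin{lemma}\label{collapse}
For $Z$ connected, the natural map $\Phi_e(Z)\to|Z|\times Y_e(\tau(Z))$ is an
equivalence.
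\end{lemma}

\begin{proof}
Write $\tau=\tau(Z)$. The map is the colimit of the epimorphisms
$Y_e(\sigma)\to Y_e(\tau)$ over the connected $\infty$-category $P/Z$ of elements
$(\sigma,z)$ of $Z$. It is thus an epimorphism, and it suffices to find a left
inverse.

Let $t\in J\smallsetminus\tau$. Each element $(\sigma,z)$ gives a conjugacy class of
homomorphisms
$$N\To N^J\To N^\sigma\To\pi_1\Phi_e(Z)\,,$$
the first map being the inclusion of the factor $t$. This class is unchanged along
the arrows of $P/Z$. It is trivial when $t\notin\sigma$, which happens for some
element, and so it is always trivial. By \ref{epis}, each map
$Y_e(\sigma)\to\Phi_e(Z)$ factors through $Y_e(\tau)$. The spaces of such
factorizations are contractible, so they assemble into the required left inverse.
\end{proof}

\begin{prop}\label{samehn}
Up to equivalence, $h_n\PSh(I_e)$ does not depend on $e$.
\end{prop}

\begin{proof}
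Let $\gamma:\Spc\to h_m\Spc$ be the canonical functor. The diagram $Y_e|_P$ is the
composite of $(e,1):P\to K(\ZZ,m+1)\times P$ with a functor to $\Spc$ which is
independent of $e$. Any functor from $K(\ZZ,m+1)$ to $\Fun(P,h_m\Spc)$ is constant,
because the core of the target is an $m$-type. Hence $\gamma Y_e\simeq\gamma Y_0$ on
$P$, and also on $P^+$, as $Y_e(\varnothing)$ is terminal.

The functor $\gamma$ preserves sums and products, and $\PSh(P)$ is the free
completion under sums of its subcategory of connected objects. Lemma \ref{collapse}
thus gives $\gamma\Phi_e\simeq\gamma\Phi_0$. It follows that the $\infty$-category
$\D$ of triples $(Z,U,\gamma\Phi_e(Z)\to\gamma U)$, with $Z\in\PSh(P)$ and
$U\in\Spc$, is independent of $e$.

By \eqref{triples}, there is an essentially surjective functor $\PSh(I_e)\to\D$. A
mapping space of its source has the form
$$\Map(Z,Z')\times_V\Map(U,U')\,,\qquad V=\Map(\Phi_e(Z),U')\,,$$
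and the functor replaces $V$ by its $(m-1)$-truncation $\bar V$. The induced map is a
base change of the diagonal $V\to V\times_{\bar V}V$, whose fibers are
$(m-2)$-connected. As $m-2=n-1$, we get $h_n\PSh(I_e)\simeq h_n\D$.
\end{proof}

\begin{lemma}\label{nosection}
The $1$-truncation map $Y_e\to BN^\bullet$ has a section in $\Fun(P,\Spc)$ if and
only if $e=0$.
\end{lemma}

\begin{proof}
For $e=0$, a point of $K(\ZZ,m)$ gives a section. Conversely, assume that a section
exists. The fiber of $Y_e(\sigma)\to BN^\sigma$ is the join $E_e(\sigma)*N^\sigma$.
Pulling back along $BN^J\to BN^\sigma$, we regard these joins as a functor on
$P'=P\times BN^J$. The section gives a point of its limit.

For a functor $F:P'\to\Spc$, let $\varepsilon_F:\ZZ\to c(F)$ be the cofiber of the
augmentation $C_*(F)\to\ZZ$, in diagrams of chain complexes on $P'$. A point of the
limit of $F$ makes $\varepsilon_F$ null. For a join, we have
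$c(F*F')=c(F)\otimes c(F')$ and
$\varepsilon_{F*F'}=\varepsilon_F\otimes\varepsilon_{F'}$. The first Postnikov
truncation of $c(E_e)$ is $\ZZ[m+1]$, and the resulting map $\ZZ\to\ZZ[m+1]$ is the
primary obstruction to a section of $E_e$, namely $\pm e$. The map
$\varepsilon_{N^\bullet}$ is the class of the extension
$$0\To\mathfrak a\To\ZZ[N^\bullet]\To\ZZ\To0\,.$$
The connecting homomorphism of this extension therefore kills the image of $e$ in
$H^{m+1}(P';\ZZ)$. As $P$ is a retract of $P'$, it remains to prove that
$H^{m+1}(P';\ZZ[N^\bullet])=0$.

Let $C$ be the cellular cochain complex of a finite classifying space of
$\mathrm{Hig}$, with coefficients in the group ring. Since the group is infinite,
$H^0(C\otimes M)=0$ for every abelian group $M$. Thus tensoring with $C$ raises the
lowest degree of cohomology by at least one, and $C^{\otimes k}$ has no cohomology in
degrees $<k$. For $\sigma\in P$, this gives $H^b(N^\sigma;\ZZ[N^\sigma])=0$ when
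$b\leq m+1$. By the Hochschild--Serre spectral sequence, $H^b(N^J;\ZZ[N^\sigma])=0$ in
the same range. Taking the homotopy limit over $P$ preserves this vanishing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exotic}]
By Proposition \ref{samehn}, we only have to show that $\PSh(I_0)$ and $\PSh(I_1)$ are
not equivalent. All endomorphism spaces of $I_e$ are contractible, so $I_e$ is
idempotent complete. An equivalence of presheaf $\infty$-categories would thus come
from an equivalence $I_1\simeq I_0$. The latter preserves $o$, which is the only
object with a map to every object. Hence $Y_1|_P$ would be the composite of $Y_0|_P$
with an automorphism of $P$. This contradicts Lemma \ref{nosection}.
\end{proof}

\begin{sch}
The $\infty$-category $\PSh(I)$ is rigid when $I$ is an ordinary category or an
$\infty$-groupoid, and more generally when $I$ is the domain of a right fibration over
an ordinary category. For an arbitrary small $\infty$-category $I$, no fixed finite
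truncation determines it. The results of Section \ref{sec2} remain valid in that
generality. What fails for the $\infty$-topoi $\PSh(I_0)$ and $\PSh(I_1)$ is the
existence of taut resolutions.
\end{sch}

\begin{thebibliography}{CNS26}

\bibitem[AC23]{AC} K.~Arlin and J.~D. Christensen, \emph{Detecting isomorphisms in the
homotopy category}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem[BK12]{BK} C.~Barwick and D.~M. Kan, \emph{Relative categories: another model
for the homotopy theory of homotopy theories}, Indag. Math. \textbf{23} (2012).

\bibitem[BDH80]{BDH} G.~Baumslag, E.~Dyer, and A.~Heller, \emph{The topology of
discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980).

\bibitem[CNS22]{CNS} A.~Canonaco, A.~Neeman, and P.~Stellari, \emph{Uniqueness of
enhancements for derived and geometric categories}, Forum Math. Sigma \textbf{10}
(2022).

\bibitem[CNS26]{CNS2} A.~Canonaco, A.~Neeman, and P.~Stellari, \emph{Metrics on
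triangulated categories and their enhancements}, arXiv:2607.12865.

\bibitem[Cis08]{Ci2} D.-C. Cisinski, \emph{Propri\'et\'es universelles et extensions de
Kan d\'eriv\'ees}, Theory Appl. Categ. \textbf{20} (2008).

\bibitem[Cis09]{Ci1} D.-C. Cisinski, \emph{Locally constant functors}, Math. Proc.
Cambridge Philos. Soc. \textbf{147} (2009).

\bibitem[Cis19]{Ci3} D.-C. Cisinski, \emph{Higher categories and homotopical algebra},
Cambridge University Press, 2019.

\bibitem[Dug01]{Du} D.~Dugger, \emph{Combinatorial model categories have
presentations}, Adv. Math. \textbf{164} (2001).

\bibitem[DS09]{DS} D.~Dugger and B.~Shipley, \emph{A curious example of
triangulated-equivalent model categories which are not Quillen equivalent}, Algebr.
Geom. Topol. \textbf{9} (2009).

\bibitem[DV73]{DV} E.~Dyer and A.~T. Vasquez, \emph{Some small aspherical spaces}, J.
Austral. Math. Soc. \textbf{16} (1973).

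\bibitem[Gro83]{Gr} A.~Grothendieck, \emph{Pursuing stacks}, manuscript, 1983.

\bibitem[HM83]{HM} P.~de~la Harpe and D.~McDuff, \emph{Acyclic groups of
automorphisms}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[HH79]{HH} J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign.
Math. \textbf{25} (1979).

\bibitem[Hoy19]{Hoy} M.~Hoyois, \emph{Topoi of parametrized objects}, Theory Appl.
Categ. \textbf{34} (2019); arXiv:1611.02267.

\bibitem[KT76]{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the
homology of a $K(\pi,1)$}, Topology \textbf{15} (1976).

\bibitem[LO10]{LO} V.~Lunts and D.~Orlov, \emph{Uniqueness of enhancement for
triangulated categories}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170,
Princeton University Press, 2009.

\bibitem[Lur]{Ker} J.~Lurie, \emph{Kerodon}, \texttt{https://kerodon.net}.

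\bibitem[Mat71]{Mat} J.~N. Mather, \emph{The vanishing of the homology of certain
groups of homeomorphisms}, Topology \textbf{10} (1971).

\bibitem[Mau81]{Mau} C.~R.~F. Maunder, \emph{A short proof of a theorem of Kan and
Thurston}, Bull. London Math. Soc. \textbf{13} (1981).

\bibitem[Rap19]{Ra} G.~Raptis, \emph{Some characterizations of acyclic maps}, J.
Homotopy Relat. Struct. \textbf{14} (2019).

\bibitem[Ren09]{Re} O.~Renaudin, \emph{Plongement de certaines th\'eories homotopiques
de Quillen dans les d\'erivateurs}, J. Pure Appl. Algebra \textbf{213} (2009).

\bibitem[Sch02]{Schl} M.~Schlichting, \emph{A note on $K$-theory and triangulated
categories}, Invent. Math. \textbf{150} (2002).

\bibitem[Sch07]{Schw} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of
Math. \textbf{166} (2007).

\bibitem[To\"e02]{To1} B.~To\"en, \emph{Vers une interpr\'etation galoisienne de la
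th\'eorie de l'homotopie}, Cah. Topol. G\'eom. Diff\'er. Cat\'eg. \textbf{43} (2002).

\bibitem[To\"e05]{To2} B.~To\"en, \emph{Vers une axiomatisation de la th\'eorie des
cat\'egories sup\'erieures}, $K$-Theory \textbf{34} (2005).

\end{thebibliography}
\end{document}
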